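\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bE}{\mathbf E}
\newcommand{\bX}{\mathbf X}
\newcommand{\bP}{\mathbf P}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\hh}{\hat h}
\newcommand{\f}{\varphi}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dist}{\operatorname{dist}}
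\newcommand{\sumw}{\sum\nolimits'_w}

\begin{document}

\title[A Lang--Lehmer Bound Over Function Fields]
{A Lang--Lehmer Lower Bound for the Canonical Height on Elliptic Curves Over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over a one-variable function field $\FF$ with algebraically closed constant field, and let $h_E^s$ be the separable degree of its $j$-invariant. We prove that a non-torsion point $P$ of degree $D$ over $\FF$ satisfies
\[
\hh(P)\ge c\,\frac{h_E^s}{D}\quad(\operatorname{char}\FF\ge5),\qquad
\hh(P)\ge c\,\frac{h_E^s}{D(\log 3D)^7}\quad(\operatorname{char}\FF=0),
\]
where $c>0$ depends only on $\FF$. Up to the value of $c$, the first bound is optimal for every $E$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two conjectures predict how small the canonical height of a non-torsion point on an elliptic curve $E$ can be. Lehmer's conjecture fixes $E$, lets the degree $D$ of the point grow, and asks for a lower bound $c/D$. Lang's conjecture fixes the field, lets $E$ vary, and asks for a lower bound proportional to the height of $E$. Over number fields, the estimates in Lehmer's direction include
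\begin{align*}
\hh(P)&\ge D^{-3-o(1)} &&\text{for all $E$ \cite{Ma},}\\
\hh(P)&\ge D^{-2-o(1)} &&\text{for non-integral $j_E$ \cite{HS90},}\\
\hh(P)&\ge D^{-1-o(1)} &&\text{given CM \cite{La} or a supersingular prime \cite{Me}.}
\end{align*}
We treat the two problems together over function fields, with the following notation.
\begin{equation}\label{eq:notation}
\framebox{\begin{tabular}{cl}
$k$ & an algebraically closed field, $\operatorname{char}k\ne2,3$.\\
$\FF$ & the function field of a curve over $k$.\\
$g,\ \gamma$ & the genus and the gonality of that curve.\\
$E/\FF$ & an elliptic curve with $j=j_E\notin k$.\\
$h_E,\ h_E^s$ & the degree and the separable degree of $\FF/k(j)$.\\
$\hh$ & the canonical height on $E(\overline\FF)$, normalized over $\FF$.
\end{tabular}}
\end{equation}
Silverman \cite{Si} proved the lower bound $1/(10500\,h_E^2D^2)$ and conjectured a bound $c(E/\FF)/D$. His estimate gets weaker as $h_E$ grows. Bounds that grow with $h_E$ are due to Hindry and Silverman \cite{HS88} and, for abelian varieties, to Looper and Yap \cite{LY} and Gao and Gu \cite{GG}. These concern rational points. Applied to the field of definition of $P$, they either involve its genus, which is not bounded in terms of $D$, or depend on its gonality in a way that is not shown to be polynomial. The natural statement containing both conjectures is the following.

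\begin{conjecture}[Lang--Lehmer]\label{conj}
With notation \eqref{eq:notation}, there is a constant $c(\FF)>0$ such that every non-torsion point $P$ of degree $D$ over $\FF$ satisfies $\hh(P)\ge c(\FF)\,h_E^s/D$.
\end{conjecture}

We prove this in positive characteristic, and up to a power of $\log D$ in characteristic $0$.

\begin{theorem}\label{thm:main}
With notation \eqref{eq:notation}, let $\KK/\FF$ have degree $D$, and let $P\in E(\KK)$ be non-torsion.
\begin{enumerate}
\item[(a)] If $\operatorname{char}k=p>0$, then
\[
\hh(P)\ge\frac{c(p)}{D}\max\Bigl\{1,\ \frac{h_E^s}{\gamma^2}\Bigr\}.
\]
\item[(b)] If $\operatorname{char}k=0$, then
\[
\hh(P)\ge\frac1D\max\Bigl\{c,\ \frac{c(g)\,h_E}{(\log3D)^7}\Bigr\}.
\]
\end{enumerate}
The constants are positive and depend only on the quantities shown.
\end{theorem}

In particular Silverman's conjecture holds, but the main point is the factor $h_E^s$ in the numerator. Both parts rest on a bound for regulators.

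\begin{theorem}\label{thm:reg}
With notation \eqref{eq:notation}, suppose that $\operatorname{char}k=p>0$ and $j\notin\FF^p$. Let $P_1,\dots,P_r\in E(\FF^{\rm sep})$ be linearly independent, and let $D$ be the degree of the field that they generate over $\FF(E[m]:p\nmid m)$. Then their height pairing satisfies
\[
\det\bigl(\langle P_i,P_l\rangle\bigr)\ge c(p,r)\,\frac{h_E^{\,r}}{\gamma D},\qquad c(p,r)>0.
\]
\end{theorem}

The exponent of $D$ is the one predicted over number fields by David and Hindry \cite{DH}.

\begin{remark}
We have not been able to remove the logarithm in Theorem~\ref{thm:main}(b), so Conjecture~\ref{conj} is not settled here in characteristic $0$. Unlike \cite{Si}, we give no numerical constants.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:reg} uses Dobrowolski's congruence \cite{Do}, with multiplicities as in Amoroso--David \cite{AD} and Hilbert functions as in Amoroso--Viada \cite{AV}. Frobenius is supplied by multiplication by $p$ at a supersingular place, as in \cite{Me}. To gain the factor $h_E/\gamma$, we adjoin a function on the base curve of degree $\gamma$ as one more coordinate of the point. Over $k(j)$, this coordinate has height only $\gamma/h_E$.

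In characteristic $0$ we estimate the discrepancy of the Galois orbit of $P$ at the poles of $j$ in two ways. Complex analysis bounds it below by a multiple of $h_E/D$, unless $\hh(P)$ is already large. Reduction modulo $5$ and part (a) bound it above.
\end{remark}

Sections~\ref{sec:not} and~\ref{sec:prev} fix notation and recall known results. Section~\ref{sec:disc} studies the discrepancy, with two proofs deferred to the appendices. Sections~\ref{sec:hilb} and~\ref{sec:frob} contain the zero estimate and the Frobenius argument. The theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:sharp} shows that they are sharp.

\section{Notation}\label{sec:not}

For a finite extension $\KK/\FF$, the letter $w$ denotes a valuation of $\KK$ extending a normalized valuation of $\FF$, and $|\cdot|_w=\exp(-w(\cdot))$. The symbol $\sumw$ is the sum over all $w$ with weights $[\KK_w:\FF_w]/[\KK:\FF]$. We put
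\[
h_\FF(x)=\sumw\log^+|x|_w,\qquad \hh(P)=\tfrac12\lim_{m\to\infty} m^{-2}h_\FF(x(mP)).
\]
Thus $h_E=h_\FF(j)$. The height normalized over $\KK$ is $\hh_\KK=[\KK:\FF]\hh$. Conjugacy refers to $\operatorname{Aut}(\overline\FF/\FF)$, and $E[m]$ is a group of geometric points. We write $A\ll B$ for $A\le CB$, with $C$ depending only on the parameters allowed in the statement being proved.

The curve $E$ is a quadratic twist of
\[
\cE_j:\ y^2=x^3+3j(1728-j)x+2j(1728-j)^2,
\]
which has good reduction away from $j=0,1728,\infty$. Passing to this twist at most doubles the degree of a point. So, except in Theorem~\ref{thm:reg}, \emph{we assume that $E=\cE_j$}.

\section{Material from Earlier Work}\label{sec:prev}

We recall the local heights of N\'eron and Tate \cite[Chapters V and VI]{ATAEC}. Put $J_w=\max\{0,-w(j)\}$. After a finite extension, $E$ has good reduction at $w$ if $J_w=0$, and is a Tate curve $\mathbb G_m/q_w^\ZZ$ with $w(q_w)=J_w$ otherwise. In the second case, if $z$ represents $P$, we put $\f_w(P)=w(z)/J_w\in\RR/\ZZ$. This homomorphism is well defined up to sign. For $P\ne O$ the local height is
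\[
\lambda_w(P)=i_w(P)+\tfrac12J_w\mathsf B_2(\f_w(P)),\qquad
\mathsf B_2(t)=\sum_{n\ge1}\frac{\cos2\pi nt}{\pi^2n^2}.
\]
Here $i_w=\frac12\log^+|x|_w\ge0$, computed on the good model or the Tate model. On the Tate curve, $i_w(P)=w(1-z)$ if $w(z)=0$. Summing over $w$ gives
\[
\hh=I+B,\qquad I=\sumw i_w,\qquad B=\tfrac12\sumw J_w\mathsf B_2\circ\f_w .
\]
The function $B$, called the Bernoulli part in \cite{LS}, is also defined at $O$, where $B(O)=h_E/12$.

Put $R(P)=x(P)/(j-1728)-1$. In terms of Tate's coordinate $X$ we have $R=12X(1+O(q_w))+O(q_w)$. The series for $X$ therefore gives
\begin{equation}\label{eq:R}
J_w\dist(\f_w(P),\ZZ)=\min\bigl\{\max\{w(R(P)),0\},\ J_w/2\bigr\}.
\end{equation}
This holds for any real valuation with $w(j)<0$ and residue characteristic other than $2$ and $3$.

\begin{lemma}\label{lem:galois}
Let $\operatorname{char}k=p>0$.
\begin{enumerate}
\item[(a)] If $\FF=k(j)$, torsion points of the same order are conjugate up to sign.
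\item[(b)] There is a multiple $N_0=N_0(p,g)$ of $p$ such that a torsion point $T$ is conjugate to $\ell T$ whenever $\ell\equiv1\pmod{N_0}$ is prime to the order of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Galois acts on torsion through $\ZZ_p^*\times\prod_{\ell\ne p}\mathrm{SL}_2(\ZZ_\ell)$. For $\FF=k(j)$, the image and $-1$ generate this group, by Igusa's theorem (see \cite[\S1]{Po}). Poonen \cite[\S7]{Po} proved that in general the index of the image is bounded in terms of $p$ and $\gamma\le g+1$. There are finitely many open subgroups of each index, so the image contains a principal congruence subgroup of level $N_0(p,g)$.
\end{proof}

\section{The Discrepancy}\label{sec:disc}

For finitely supported real measures on $E(\overline\FF)$, put
\[
\langle\mu,\nu\rangle=\sum_{P,Q}\mu(P)\nu(Q)B(P-Q),\qquad \hh(\mu)=\sum_P\mu(P)\hh(P).
\]
The Fourier series of $\mathsf B_2$ shows that the pairing is positive semidefinite. Following \cite{BP}, we call $\|\mu\|^2=\langle\mu,\mu\rangle$ the \emph{discrepancy}. If $\mu$ is the uniform probability measure on distinct points $P_1,\dots,P_D$, then $B=\hh-I$ and the parallelogram law give
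\begin{equation}\label{eq:identity}
0\le\|\mu\|^2-\frac{h_E}{12D}+\frac1{D^2}\sum_{i\ne l}I(P_i-P_l)\le2\hh(\mu).
\end{equation}
In particular we recover the inequality behind \cite{HS90,BP,Si},
\begin{equation}\label{eq:upper}
\|\mu\|^2\le\frac{h_E}{12D}+2\hh(\mu).
\end{equation}
We write $\mu_P$ for the uniform probability measure on the conjugates of $P$, and we set
\[
\chi=2g+3h_E^s .
\]
The next lemma improves \eqref{eq:upper} when $j$ is inseparable. It uses the differential that appears in $p$-descent \cite{Vo}.

\begin{lemma}\label{lem:prim}
Let $\operatorname{char}k=p>0$ and $j\in\FF^p$. Let $P$ be non-torsion, with $\KK=\FF(P)$ separable of degree $D$ and $x(P)\notin\KK^p$. Then $\|\mu_P\|^2\le\chi/D+2\hh(P)$.
\end{lemma}

\begin{proof}
The differential $\eta=dx(P)/y(P)$ of $\KK$ is non-zero. Let $w$ lie over $v$, and let $\varpi$ be a uniformizer of $\FF_v$. Put $\partial=\varpi\,d/d\varpi$ at the places where $j\in\{0,1728,\infty\}$, of which there are at most $3h_E^s$. Put $\partial=d/d\varpi$ elsewhere. With $\Delta$ the discriminant of $E$, we claim that
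\begin{equation}\label{eq:local}
w(\eta(\partial))+\tfrac1{12}w(\Delta)\ge\tfrac1{12}J_w-\sum_{P'\ne P}i_w(P-P'),
\end{equation}
where $P'$ runs over the conjugates of $P$.

There is a tame extension $L/\FF_v$, trivial at the places of the second kind, such that $E$ becomes a curve with good reduction or a Tate curve over $L^p$. Since $\partial$ kills $L^p$, we may compute the left side of \eqref{eq:local} on that model.

In the good case, let $z$ be the value at $P$ of a local coordinate on its residue disc, defined over $L^p$. Then $\eta(\partial)$ is a unit times $\partial z$. In the Tate case, let $z$ represent $P$. Then $\eta(\partial)=2\,\partial z/z$. Let $F$ be the minimal polynomial of $z$ over $L$, so that $F'(z)\partial z=-F^\partial(z)$. Let $\Sigma$ be the sum of $i_w(P-P')$ over the other $L$-conjugates of $P$. In the good case $w(F'(z))=\Sigma$ and $w(F^\partial(z))\ge0$. In the Tate case $\partial$ does not lower valuations on $L$, so
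\[
w(zF'(z))=w(z)\deg F+\Sigma,\qquad w(F^\partial(z))\ge w(z)\deg F.
\]
This proves \eqref{eq:local}.

Since $\KK/\FF$ is separable, $\sumw w(\eta/d\varpi)=2g-2$. Summing \eqref{eq:local} gives $\sum_{P'\ne P}I(P-P')\ge h_E/12-\chi$. Now apply \eqref{eq:identity}.
\end{proof}

\begin{lemma}\label{lem:tors}
Let $\operatorname{char}k=p>0$.
\begin{enumerate}
\item[(a)] For a torsion point $T\ne O$, we have $B(T)=-p^{1-2b}h_E/12$ if $T$ has order $p^b$, and $B(T)=0$ if its order is not a power of $p$.
\item[(b)] Let $0\le\mu\le\nu$ be supported on torsion points whose orders are not divisible by $p^{a+1}$, with $\mu$ Galois invariant. Then $\|\mu\|^2\le2N_0(a+1)^2\|\nu\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=h_E/12$.

(a) We may assume that $\FF=k(j)$. Then $B(T)$ depends only on the order of $T$, by Lemma~\ref{lem:galois}(a). Each $\f_w$ maps $E[m]$ onto $\frac1m\ZZ/\ZZ$, where $\mathsf B_2$ has mean $1/(6m^2)$. Hence $\sum_{T\in E[m]}B(T)=\kappa p^{-b}$ for $p^b\,\|\,m$. M\"obius inversion gives the result.

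(b) Let $p^{b(T)}$ be the $p$-part of the order of $T$, and let $p^c\,\|\,N_0$. By Lemma~\ref{lem:galois}(b), $\mu$ is constant on $T+E[p^{\max\{b(T)-c,0\}}]$. Since $B\le0$ at non-zero torsion points, keeping only the pairs within these cosets gives
\[
\|\mu\|^2\le\kappa p^c\sum_T\mu(T)^2p^{-b(T)}.
\]
It remains to show that $\kappa\sum\nu(T)^2p^{-b(T)}\le2(a+1)^2\|\nu\|^2$. Points with different prime-to-$p$ parts are orthogonal, so we may assume that $\nu$ is supported on $E[p^a]$.

Let $\Theta=\sum_{i=0}^a\theta_i\mathbf 1_{E[p^i]}$, where $\theta_i=i+1$ for $i<a$ and $\theta_a=2(a+1)$. Then $0<\Theta\le2(a+1)^2$ on $E[p^a]$. If $T$ has order $p^b$, then
\[
\sum_{T'}\Theta(T')B(T-T')=\kappa p^{-b}\Bigl(\sum_{i=b}^a\theta_ip^{b-i}-\sum_{i<b}\theta_ip^{i+1-b}\Bigr)\ge\kappa p^{-b},
\]
because the first sum is at least $(b+1)\frac p{p-1}$ and the second is at most $b\frac p{p-1}$. Finally,
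\[
2\nu(T)\nu(T')\le\nu(T)^2\frac{\Theta(T')}{\Theta(T)}+\nu(T')^2\frac{\Theta(T)}{\Theta(T')},
\]
with equality for $T=T'$. Multiplying by $B(T-T')$ and summing gives $\|\nu\|^2\ge\kappa\sum\nu(T)^2p^{-b(T)}/\Theta(T)$.
\end{proof}

In characteristic $0$ we need two further results, proved in Appendices~\ref{app:theta} and~\ref{app:red}. The first is a converse to \eqref{eq:upper}.

\begin{proposition}\label{prop:lower}
Let $k=\CC$, and let $\mu$ be the uniform probability measure on $D$ distinct points. Then $h_E/D\ll\|\mu\|^2+\hh(\mu)$, with an absolute constant.
\end{proposition}

For the second, let $k=\CC_p$ with $p\ge5$. The Gauss valuation of $k(j)$ has finitely many extensions to $\FF$. Their residue fields $\FF_\alpha$ are function fields in characteristic $p$ of genus at most $g$ \cite{BPR}, and $E$ reduces to $\cE_j/\FF_\alpha$. A Galois invariant measure $\mu$ reduces to Galois invariant measures $\mu_\alpha$ on $\cE_j(\overline\FF_\alpha)$. Put $\|\bar\mu\|^2=\sum\|\mu_\alpha\|^2$ and $\hh(\bar\mu)=\sum\hh(\mu_\alpha)$, each term being normalized over $\FF_\alpha$.

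\begin{proposition}\label{prop:red}
Let $\mu$ be the uniform probability measure on a finite Galois stable set of non-torsion points. Then $\hh(\bar\mu)\le\hh(\mu)$, and
\[
\|\mu\|^2\le2\|\bar\mu\|^2+4\hh(\mu),\qquad \|\bar\mu\|^2\le2\|\mu\|^2+4\hh(\mu).
\]
\end{proposition}

\section{Bounds for Hilbert Functions}\label{sec:hilb}

Let $\operatorname{char}k=p>0$, let $\cF/k(t)$ be a separable algebraic extension, and let $\bX=(\PP^1_\cF)^n$. A \emph{variety} is an integral closed subscheme $W\subseteq\bX$ that meets $\mathbb A^n$. We write $\iota(W)$ for the common multiplicity of its geometric components.

Fix positive rational weights $a_1,\dots,a_n$. If $\dim W=d$, its degree with respect to $\mathcal O(a_1,\dots,a_n)$ is
\begin{equation}\label{eq:deg}
\deg W=d!\sum_{\#S=d}\deg_SW\prod_{i\in S}a_i,
\end{equation}
where $\deg_SW$ is the degree of the projection $W\to(\PP^1)^S$.

For $L>0$ with all $La_i\in\ZZ$, let $\cP_L\subset\cF[X_1,\dots,X_n]$ consist of the polynomials of degree at most $La_i$ in each $X_i$. For a finite set $Z$ of varieties, let $U(Z,T,L)\subseteq\cP_L$ consist of those with order at least $T$ along every member of $Z$. Let $H(Z,T,L)$ be the codimension of $U(Z,T,L)$.

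Derivatives are divided (Hasse) derivatives in $t,X_1,\dots,X_n$. They preserve $\cP_L$. By the Zariski--Nagata theorem, a polynomial has order at least $T$ along $W$ exactly when its derivatives of order less than $T$ vanish on $W$. At a separable closed point, the derivatives in the $X_i$ suffice.

\begin{lemma}\label{lem:up}
If a separable closed point $\bx\in\mathbb A^n$ lies on a variety $W$ of dimension $d$, then
\[
H(\bx,T,L)\le(n+1)\,T^{n-d}L^d\deg W/\iota(W).
\]
\end{lemma}

\begin{proof}
We work over $\overline\cF$ and impose order $T$ along each reduced component $W_1$ of $W$. Choose $n-d$ coordinates that are generically transverse to $W_1$. It is enough that the at most $T^{n-d}$ derivatives of order less than $T$ in these coordinates vanish on $W_1$. A projective variety of degree $\delta$ and dimension $d$ spans a linear space of dimension less than $\delta+d$. So each derivative imposes at most $(d+1)L^d\deg W_1$ conditions.
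\end{proof}

The converse adapts the zero estimate of Philippon \cite{Ph} and the interpolation argument of Chardin and Philippon \cite{CP}.

\begin{lemma}\label{lem:low}
Let $n+1$ divide $T$. There is a finite set $\cW$ of varieties such that every member of $Z$ lies in a member of $\cW$, all of $U(Z,T,L)$ vanishes on every member of $\cW$, and
\[
\sum_{W\in\cW}T^{n-\dim W}L^{\dim W}\deg W\le C(n)\,H(Z,T,L).
\]
\end{lemma}

\begin{proof}
If $U=U(Z,T,L)$ is zero, take $\cW=\{\bX\}$. Otherwise put $\tau=T/(n+1)$. Let $U_s$ be spanned by the derivatives of order at most $s\tau$ of elements of $U$, and let $Y_s$ be its zero set. Then $\mathbb A^n\ne Y_0\supseteq\dots\supseteq Y_n$, and $Y_n$ contains the members of $Z$. By comparing dimensions, each member of $Z$ lies in a common component of some $Y_s$ and $Y_{s+1}$. Let $\cW$ be the set of all such components. It suffices to treat the subset $\cW'$ belonging to one $s$ and one dimension $d$, and one term $S$ of \eqref{eq:deg}.

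Let $\mathfrak a$ be the ideal of polynomials with order at least $\tau$ along each member of $\cW'$. Let $H_{\mathfrak a}(L)$ be the dimension of the image of $\cP_L$ modulo $\mathfrak a$. Since $U\subseteq U_s\subseteq\mathfrak a$, we have $H_{\mathfrak a}(L)\le H(Z,T,L)$.

Give $X_i$ the weight $1/a_i$, and take a monomial order refining the weight. The standard monomials of $\mathfrak a$ are closed under division. Dividing exponents by $n^2$ and rounding down maps those of weight at most $n^2L$ to those of weight at most $L$. Hence
\begin{equation}\label{eq:double}
H_{\mathfrak a}(nL)\le n^{2n}H_{\mathfrak a}(L)\le n^{2n}H(Z,T,L).
\end{equation}

Put $e=n-d$. Over $\cF(X_i:i\in S)$, each $W\in\cW'$ with $\deg_SW>0$ becomes a closed point of $(\PP^1)^e$ of degree $\deg_SW$. These points are isolated zeros of $U_s$, and hence of $e$ general elements of $U_s$. Let $Y$ be the part of the zero scheme of these $e$ elements that is supported at our points.

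The $e$ elements are sections of $\mathcal M=\mathcal O((La_i)_{i\notin S})$. Their Koszul complex, twisted by $\mathcal M^e$, has terms without higher cohomology. So its degree-$0$ hypercohomology is a quotient of $H^0(\mathcal M^e)$. Since $Y$ is open and closed in the zero scheme, $\mathcal M^e|_Y$ is a direct summand of the complex in the derived category. Thus $H^0(\mathcal M^e)\to H^0(\mathcal M^e|_Y)$ is onto.

The scheme $Y$ contains the localization of the scheme defined by $\mathfrak a$. We therefore find $\binom{\tau+e-1}{e}\sum_{W}\deg_SW$ monomials in $H^0(\mathcal M^e)$ that are independent modulo $\mathfrak a$ over $\cF(X_i:i\in S)$. Multiplying them by monomials in the $X_i$ with $i\in S$ gives
\[
H_{\mathfrak a}(nL)\ge\frac{\tau^e}{e!}\,L^d\prod_{i\in S}a_i\sum_{W\in\cW'}\deg_SW.
\]
Combine this with \eqref{eq:double}.
\end{proof}

\section{Frobenius at a Supersingular Place}\label{sec:frob}

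Let $\operatorname{char}k=p\ge5$ and $q=p^2$. Fix a supersingular curve $\bE_0$ in short Weierstrass form over the prime field. Adding $t$ to a suitable one of its two coefficients gives a curve $\bE/k(t)$ whose $j$-invariant has degree $2$ or $3$. In this section heights are normalized over $k(t)$, and
\[
\cF=k(t)\bigl(\bE[m]:p\nmid m\bigr).
\]
Each place of $\cF$ above $t=0$ gives an embedding $\cF\subset k((t))$. Let $\sigma$ raise the coefficients of a Laurent series to the $q$th power. It acts on prime-to-$p$ torsion as the $q$-Frobenius of $\bE_0$, that is, as $-p$ (compare \cite[\S3]{Po}). So it induces an automorphism of $\cF$ that does not depend on the place. Any extension of $\sigma$ to $\overline\cF$ preserves heights.

Let $n=r+1$ and $A=\bE^r\times\bE_0$. The $x$-coordinates give a map $A\to\bX$, and $[p]$ descends to a map $f=(f_1,\dots,f_n)$ of $\bX$. Each $f_i$ has good reduction $X^q$ at $t=0$, and $f_n=X^q$. Put
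\[
\Phi=\sigma^{-1}\circ f .
\]
This is a finite flat self-map of the scheme $\bX$ of degree $q^n$. It pulls $\cP_L$ back into $\cP_{qL}$.

Fix $\bP=(P_1,\dots,P_n)\in A(\cF^{\rm sep})$ with $P_1,\dots,P_r$ linearly independent and $P_n\notin\bE_0(k)$. Let $\bx\in\mathbb A^n$ be the closed point below $\bP$, and put $\hgt(\bx)=2\sum a_i\hh(P_i)$.

\begin{lemma}\label{lem:det}
There is an integer $\kappa=\kappa(p)$ with the following property. If $q^m\hgt(\bx)\le1$ and $Z=\{\Phi^l\bx:0\le l\le m\}$, then for all large $T$ with all $Ta_i\in\ZZ$,
\[
H(Z,2T,T)\le2H(\bx,\kappa T,T).
\]
\end{lemma}

\begin{proof}
We first find a spanning set of $\cP_T$ with small values, using iterates as in \cite{Ba}. The division polynomials lift $f_i$ to a pair of binary forms over $k[t]$. Let $(F_l,F_l')$ be its $l$th iterate, and put
\[
G_{i,w}(x)=\lim_{l\to\infty}q^{-l}\log\max\{|F_l(x,1)|_w,|F'_l(x,1)|_w\}.
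\]
Then $\sumw G_{i,w}(x(P))=2\hh(P)$. We have $G_{i,w}=\log^+|\cdot|_w$ except above finitely many bad places of $k(t)$, and $t=0$ is not bad. At a bad place, $G_{i,w}-2\lambda_w$ is constant. So the formulas of Section~\ref{sec:prev} show that $G_{i,w}$ is constant on every closed disc of some fixed radius $\rho_w\le1$. Put $\rho_w=1$ at the good places, and $c=-\sumw\log\rho_w$. This depends only on $p$.

Choose $N=q^l\asymp\sqrt T$. Every binary form of degree at least $2N-1$ lies in the ideal $(F_l,F'_l)$. So the forms of degree $Ta_i$ are spanned by products of powers of $F_l$ and $F'_l$ with a monomial of degree less than $2N$. At a bad place, $\log\max\{|F_l|,|F'_l|\}=NG_{i,w}+O(1)$ uniformly in $l$. Take products over $i$ and apply Cauchy's inequality. We obtain a spanning set of $\cP_T$ in $k[t][X]$ whose members $\phi$ satisfy
\begin{equation}\label{eq:cauchy}
\log|\partial_X^\beta\phi(\by)|_w\le T\sum_ia_iG_{i,w}(y_i)-|\beta|\log\rho_w+O(\sqrt T).
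\end{equation}
The error term occurs only at bad places.

Next let $w$ lie above $t=0$, and let $\phi\in U(\bx,\kappa T,T)$ have coefficients in $k[[t]]$. We claim that at every geometric point $\by$ of $Z$, and for $|\beta|<2T$,
\begin{equation}\label{eq:gain}
\log|\partial_X^\beta\phi(\by)|_w\le T\sum_ia_i\log^+|y_i|_w-(\kappa-2)T.
\end{equation}
Extend $\sigma$ to $\overline{k((t))}$. Write $\by=\sigma^{-l}f^l(\bx')$ with $\bx'$ a geometric point of $\bx$, and put $Q=q^l$. Replacing $X_i$ by $1/X_i$ where necessary, we may assume that $\bx'$ is integral. The derivatives of $\phi$ of order less than $\kappa T$ vanish at $(t,\bx')$. Taking $Q$th powers, those of $\phi^{\sigma^l}$ vanish at $(t^Q,\bx'^Q)$. This point is congruent modulo $t$ to $(t,f^l(\bx'))$. Taylor's formula gives \eqref{eq:gain}.

Let $H=H(\bx,\kappa T,T)$ and $H'=H(Z,2T,T)$, and assume that $H'>H$. Form the matrix $(\partial_X^\beta\phi(\by))$, with rows indexed by the spanning set and columns by the pairs $(\by,\beta)$ above. It has rank $H'$, so it has a non-zero minor of that size.

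At a place above $t=0$, the integral polynomials in $\cP_T$ have a basis with all but $H$ members in $U(\bx,\kappa T,T)$. Our minor is an integral combination of minors formed from this basis. Each of those has at least $H'-H$ rows that satisfy \eqref{eq:gain}. Using \eqref{eq:cauchy} at the other places, the product formula gives
\[
(H'-H)(\kappa-2)T\le H'\bigl(Tq^m\hgt(\bx)+2cT+O(\sqrt T)\bigr).
\]
Any $\kappa\ge6+4c$ will do.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $W\ne\bX$ be a variety through $\bx$, with $\iota(W)=p^e$.
\begin{enumerate}
\item[(a)] $\deg\Phi^lW\ge q^{-en}\deg W$ for all $l\ge e$.
\item[(b)] The varieties $\Phi^lW$ for $l\ge0$ are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=\dim W$, let $\widetilde W$ be the reduced preimage of $W$ in $A_{\overline\cF}$, and let $W_1$ be a component of $\widetilde W$. The map $A\to\bX$ is \'etale above $\bx$, so it is generically \'etale above $W$.

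(a) Since $[\cF:\cF^p]=p$, the reduction of $W_{\overline\cF}$ is defined over $\cF^{1/p^e}$. The map $f^e$ factors through the $p^e$-Frobenius, so $\Phi^eW$ is geometrically reduced. Its degree is at least $q^{-en}\deg W$. Images of geometrically reduced varieties are geometrically reduced. It therefore suffices to prove $\deg\Phi W\ge\deg W$ when $e=0$. For this we show that $\widetilde W\to[p]\widetilde W$ has degree at most $p^{2d}$ over $[p]W_1$.

Let $\mathfrak t\subseteq\operatorname{Lie}A$ be the space of invariant vector fields tangent to $W_1$, so $\dim\mathfrak t\le d$. Let $Q_0$ generate $\bE[p]$. It is defined over $(\cF^{\rm sep})^{1/p}$. It is not defined over $\cF^{\rm sep}$, because $j(\bE)$ is not a $p$th power there. The points of $A[p]$ are the $vQ_0$ with $v\in(\ZZ/p\ZZ)^r$.

Suppose that $W_1+vQ_0\subseteq\widetilde W$. Then both $W_1$ and $W_1+vQ_0$ are defined over $\cF^{\rm sep}$. A non-zero derivation of $(\cF^{\rm sep})^{1/p}$ over $\cF^{\rm sep}$ fixes both varieties and moves $Q_0$ by a non-zero tangent vector. Hence the direction $v$ lies in $\mathfrak t$. If these $v$ span a space of dimension $s$, the separable degree of our map is at most $p^s$.

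For the inseparable degree, write $[p]=V\circ\Fr$. Frobenius has degree $p^d$ on $W_1$. The isogeny $V$ is \'etale on the first $r$ factors and has degree $p$ on the last. So the inseparable degree is $p^{d+\epsilon}$ with $\epsilon\le1$, and $\epsilon=1$ forces $\operatorname{Lie}\bE_0\subseteq\mathfrak t$. Thus $s+\epsilon\le d$, as required.

(b) If not, we may pass to an iterate and assume that $W$ is periodic. Take $W_1$ through $\bP$. The varieties $[p^l]W_1$ have bounded degree, so $[p^l]$ has degree at least a constant times $p^{2ld}$ on $W_1$.

Either $W_1=W'\times\bE_0$ with $W'\subseteq\bE^r$, or $W'=W_1$ maps generically finitely to $\bE^r$. In both cases the inseparable degree of $[p^l]$ on $W'$ is $O(p^{l\dim W'})$, because $\bE$ is ordinary. The separable degree is the number of $p^l$-torsion points in the stabilizer of $W'$, and it must be at least a constant times $p^{l\dim W'}$. So the stabilizer has dimension $\dim W'$, and $W_1$ is a coset of a proper abelian subvariety.

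Thus $W_1$ is contracted by a map $\psi$ that is either the last projection or a non-zero integer combination of the first $r$ projections. A power of $\sigma^{-1}[p]$ fixes $W_1$, and hence fixes $\psi(\bP)$. So $\hh(\psi(\bP))=0$, contrary to the choice of $\bP$.
\end{proof}

\begin{proposition}\label{prop:product}
We have $\hh(P_1)\cdots\hh(P_n)\ge c(p,n)/[\cF(\bx):\cF]$.
\end{proposition}

\begin{proof}
We choose a large integer $m$, and then a much larger integer $\Lambda$, in terms of $p$ and $n$. Implied constants depend on neither. It suffices to show that $\hgt(\bx)\ge q^{-m}\Lambda^{-2n}$ whenever $\prod a_i\ge[\cF(\bx):\cF]$, since we can then take $a_i$ nearly proportional to $1/\hh(P_i)$. Suppose that this fails.

Let $\Delta_d$ be the least degree of a $d$-dimensional variety through $\bx$. Then $\Delta_0\le\Delta_n$. Multiplying the weights by $\Lambda^s$ multiplies $\Delta_d$ by $\Lambda^{sd}$. The least $d$ that minimizes $\Lambda^{sd}\Delta_d$ is less than $n$ and is non-increasing in $s\ge0$. So it takes the same value at three consecutive integers $s\le2n$. Rescaling by the middle one, we obtain
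\begin{equation}\label{eq:gap}
q^m\hgt(\bx)\le1,\qquad \Delta_{d'}\ge\Lambda\Delta_d\quad\text{for all }d'\ne d.
\end{equation}
Let $T$ be large and sufficiently divisible.

By Lemmas~\ref{lem:low} and~\ref{lem:up}, there is a variety $W\ni\bx$ on which $U(\bx,T,q^mT)$ vanishes, with
\[
q^{m\dim W}\deg W\ll T^{-n}H(\bx,T,q^mT)\ll q^{md}\Delta_d .
\]
By \eqref{eq:gap}, $\dim W=d$. Applying Lemma~\ref{lem:up} to $W$ itself gives $p^e=\iota(W)\ll1$.

Let $Z=\{\Phi^l\bx\}$ and $Z'=\{\Phi^lW\}$, with $0\le l\le m$. If $\phi\in U(Z,2T,T)$, every derivative of $\phi$ of order at most $T$ pulls back under $\Phi^l$ into $U(\bx,T,q^mT)$. It therefore vanishes on $\Phi^lW$. So $\phi\in U(Z',T,T)$, and Lemmas~\ref{lem:det} and~\ref{lem:up} give
\[
H(Z',T,T)\le H(Z,2T,T)\le2H(\bx,\kappa T,T)\ll T^n\Delta_d .
\]
By Lemma~\ref{lem:low}, the members of $Z'$ are covered by varieties of total degree $\ll\Delta_d$. If one of these, say $W'$, contains $\Phi^lW$, then a component of $\Phi^{-l}W'$ through $\bx$ has degree $\ll q^{mn}\Delta_d$. By \eqref{eq:gap} it has dimension $d$, so $W'=\Phi^lW$. Lemma~\ref{lem:orbit} now gives
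\[
(m-e)\,q^{-en}\Delta_d\le\sum_{l=0}^m\deg\Phi^lW\ll\Delta_d .
\]
Since $e\ll1$, this is false for large $m$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
There is a separable extension $\FF'/\FF$ of degree at most $6$, containing a solution $t$ of $j(\bE)=j_E$, over which $E\cong\bE$. It is separable over $k(t)$, of degree at most $3h_E$. Heights over $k(t)$ are $\deg j(\bE)/h_E$ times heights over $\FF$.

Choose $u\in\FF$ of degree $\gamma$, and $P_{r+1}\in\bE_0$ with $x(P_{r+1})=u$. Then $[\cF(\bx):\cF]\le3h_ED$. Written with heights over $\FF$, Proposition~\ref{prop:product} says that
\[
\frac{\gamma}{h_E}\prod_{i=1}^r\frac{\hh(P_i)}{h_E}\gg\frac1{h_ED}.
\]
By Hermite's inequality, we may change the basis of the lattice $\sum\ZZ P_i$ so that $\prod\hh(P_i)\ll\det(\langle P_i,P_l\rangle)$. This does not change $D$.
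\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
Write $j=j_0^{p^a}$ with $j_0\in\FF\smallsetminus\FF^p$, and let $E_b=\cE_{j_0^{p^b}}$. The isogenies $\Fr:E_b\to E_{b+1}$ and $V:E_{b+1}\to E_b$ multiply heights by $p$. We abbreviate $h_E^s$ to $h^s$.

Assume first that $E_1[p]\subseteq E_1(\FF)$. Then $E_b[p]=\ker V$ is rational for all $b\ge1$. We claim that every non-torsion point $P$ of exact degree $D$ on any $E_b$ satisfies
\begin{equation}\label{eq:claim}
D\hh(P)\gg\frac{(h^s)^2}{\gamma\chi}.
\end{equation}
If $\FF(P)$ has inseparable degree $p^i$, replacing $P$ by $\Fr^iP$ does not increase $D\hh(P)$. So we consider only separable points and use induction on $b$.

If $p^bh^s\le24p\chi$, which includes the case $b=0$, apply Theorem~\ref{thm:reg} to $V^bP$. This gives $D\hh(P)\gg h^s/(\gamma p^b)$, and \eqref{eq:claim} follows. Otherwise fix $O\ne T\in E_b[p]$. There are three cases.
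\begin{itemize}
\item If $x(P)\in\FF(P)^p$, then $P=\Fr(P')$ with $P'\in E_{b-1}(\FF(P))$. We apply induction to $P'$.
\item If $P+T$ is conjugate to $P$, then $VP$ has degree at most $D/p$. We apply induction to $VP$.
\item Otherwise no two conjugates of $P$ differ by $T$. Let $\mu'$ be the translate of $\mu_P$ by $T$. Lemmas~\ref{lem:prim} and~\ref{lem:tors}(a) give
\[
-\frac\chi D-2\hh(P)\le-\|\mu_P\|^2\le\langle\mu_P,\mu'\rangle\le-\frac{p^bh^s}{12pD}+2\hh(P).
\]
Hence $D\hh(P)\ge p^{b-1}h^s/96$.
\end{itemize}
The first two steps do not increase $D\hh(P)$, so this proves \eqref{eq:claim}.

In general, take $u\in\FF\smallsetminus k$, and put $\delta=[\FF:k(j_0,u)]$ and $\FF_1=k(j_0,u,E_1[p])$. Adjoining $E_1[p]$ is a separable extension of degree less than $p$. Hence
\[
h_1:=[\FF_1:k(j_0)]\ge h^s/\delta,\qquad \gamma_1:=[\FF_1:k(u)]\le p\,h_\FF(u)/\delta.
\]
The genus of $k(j_0,E_1[p])$ depends only on $p$. So the Castelnuovo--Severi inequality bounds the genus of $\FF_1$ by $O(h_1\gamma_1)$. Applying \eqref{eq:claim} over $\FF_1$, and using $\FF_1(P)\subseteq\KK(E_1[p])$, we get
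\[
p\,\hh_\KK(P)\ge\hh_{\FF_1(P)}(P)\gg\frac{h_1}{\gamma_1^2}\gg\frac{\delta h^s}{h_\FF(u)^2}.
\]
Take $u=j_0$, and then take $u$ of degree $\gamma$.
\end{proof}

\begin{corollary}\label{cor:disc}
If $\operatorname{char}k=p>0$, every non-torsion $P\in E(\overline\FF)$ satisfies $\|\mu_P\|^2\le C(p,g)\hh(P)$.
\end{corollary}

\begin{proof}
Frobenius multiplies both sides by $p$. So we may assume that $P$ is separable and that either $j\notin\FF^p$ or $x(P)\notin\FF(P)^p$. Then \eqref{eq:upper} or Lemma~\ref{lem:prim} gives $\|\mu_P\|^2\le\chi/D+2\hh(P)$. By Theorem~\ref{thm:main}(a), $\chi/D\ll h_E^s/D\ll\hh(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
We may assume that $\KK=\FF(P)$. The data are defined over a countable algebraically closed field, so we may take $k$ to be $\CC$ or $\CC_5$ as needed.

We begin with the second bound. Let $p=5$, let $N_0$ be as in Lemma~\ref{lem:galois} for all genera up to $g$, and put $L=\log3D$. If $\FF(\ell P)\ne\FF(P)$ for a prime $\ell$, then some conjugate of $P$ differs from $P$ by a point of order $\ell$. It follows that $\FF(\ell mP)\ne\FF(mP)$ for all $m$ prime to $\ell$. So, as in \cite{Do}, there are at most $\log_2D$ such primes.

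Let $M=\lceil CL^2\rceil$, with $C$ large in terms of $g$. Let $S$ consist of the first $M$ remaining primes $\ell\equiv1\pmod{N_0}$, and let $X=\max S\ll M\log M$. Put
\[
\mu=\mu_P,\qquad \nu=\frac1M\sum_{\ell\in S}[\ell]_*\mu .
\]
The points $\ell P$ have different heights, so $\nu$ is uniform on $MD$ distinct points.

Split the reductions into torsion and non-torsion parts, $\bar\mu=\bar\mu^t+\bar\mu^n$ and $\bar\nu=\bar\nu^t+\bar\nu^n$. Corollary~\ref{cor:disc}, convexity and Proposition~\ref{prop:red} give
\[
\|\bar\mu^n\|^2\ll\hh(P),\qquad\|\bar\nu^n\|^2\ll X^2\hh(P).
\]
A point in the support of $\bar\mu^t$ has at most $D$ conjugates. By Lemma~\ref{lem:galois}(b), its order $m$ satisfies $\#(\ZZ/m\ZZ)^*\le N_0D$. So $m$ has $O(L)$ prime factors, counted with multiplicity. In particular, at least half of the primes in $S$ permute the conjugates of this point. Thus $\bar\mu^t\le2\bar\nu^t$, and Lemma~\ref{lem:tors}(b) gives $\|\bar\mu^t\|^2\ll L^2\|\bar\nu^t\|^2$.

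Combining these estimates with Propositions~\ref{prop:lower} and~\ref{prop:red} and with \eqref{eq:upper},
\begin{align*}
\frac{h_E}D&\ll\|\mu\|^2+\hh(P)\ll\|\bar\mu^t\|^2+\hh(P)\ll L^2\|\bar\nu^t\|^2+\hh(P)\\
&\ll L^2\bigl(\|\nu\|^2+X^2\hh(P)\bigr)\ll\frac{L^2}{M}\cdot\frac{h_E}{D}+L^2X^2\hh(P).
\end{align*}
The implied constants do not depend on $C$. For large $C$ the first term on the right is absorbed by the left side. Since $L^2X^2\ll L^7$, the second bound follows.

For the first bound we may assume that $\FF=k(j)$, since $\hh_\KK(P)\ge\hh_{k(j,P)}(P)$. Let $\mu$ be uniform on the conjugates of $\pm P$. By Proposition~\ref{prop:lower}, it suffices to prove $\|\mu\|^2\ll\hh(P)$.

For a symmetric Galois invariant probability measure $\nu$, let $\hat\nu(n)$ be the Fourier coefficients of $\f_{w*}\nu$ at a pole $w$ of $j$. Then $2\pi^2\langle\mu,\nu\rangle=\sum_{n\ge1}\hat\mu(n)\hat\nu(n)/n^2$. If $\mu$ and $\nu$ have disjoint supports, then $\langle\mu,\nu\rangle\le\hh(\mu)+\hh(\nu)$. We apply this to $[4]_*\mu$ and to the following Hecke transform $\nu$.

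Let $\psi_i:E\to\cE_{j_i}$ be the three $2$-isogenies. At a pole of $j$, one of them doubles $J_w$ and preserves $\f_w$, while the other two halve $J_w$ and double $\f_w$. The $j_i$ are conjugate, so they have the same height as $j$. Identify each $k(j_i)$ with $k(j)$, and let $\nu$ be the average of the three uniform measures on the conjugates of $\pm\psi_iP$. It is supported on points of height $2\hh(P)$, and $\hat\nu(n)=\frac23\hat\mu(n)+\frac13\hat\mu(2n)$.

Let $v=(\hat\mu(n)/n)_{n\ge1}\in\ell^2$, and let $\mathsf S$ be the contraction $(\mathsf Sv)_n=v_{2n}$. Our two inequalities say that
\[
\langle v,\mathsf S^2v\rangle\ll\hh(P),\qquad \|v+\mathsf Sv\|^2\le2\langle v,v+\mathsf Sv\rangle\ll\hh(P).
\]
Since $v=\mathsf S^2v+(1-\mathsf S)(v+\mathsf Sv)$, we get $\|v\|^2\ll\hh(P)+\|v\|\hh(P)^{1/2}$. Hence $\|\mu\|^2\ll\hh(P)$.
\end{proof}

\section{Sharpness of the Estimates}\label{sec:sharp}

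Let $E/\FF$ be arbitrary, and write $j=j_0^{p^a}$ as above, reading $p^a=1$ in characteristic $0$. Choose $Q\in\cE_{j_0}$ whose $x$-coordinate is a fixed large power of $j_0$. It has degree at most $2$, and $0<\hh(Q)\ll h_E^s$. A point $P$ with $V^a(mP)=Q$ has degree $D\ll p^am^2$ and height $\hh(Q)/(p^am^2)$. So $\hh(P)\ll h_E^s/D$ for points of arbitrarily small height on every $E$. Thus the bound in Conjecture~\ref{conj} is the best possible, and $h_E^s$ cannot be replaced by $h_E$.

For Theorem~\ref{thm:reg}, fix independent $Q_1,\dots,Q_r\in E(\FF)$ and let $mP_i=Q_i$. This divides the regulator by $m^{2r}$. If $p\nmid m$, the $P_i$ generate a separable extension of degree at most $m^{2r}$, so the exponent of $D$ is sharp. Taking that extension as the base field shows that the exponent of $\gamma$ is sharp too.

If instead $m=p^b$, the $P_i$ lie in $\mathbb L^{1/p^b}$ for a separable extension $\mathbb L/\FF$ of degree at most $p^{br}$. Then $D\le m^{r+1}$. So for $r\ge2$, Theorem~\ref{thm:reg} is false for inseparable points.

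\appendix

\section{A Lower Bound for the Discrepancy via Theta Functions}\label{app:theta}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
All three terms scale in the same way under extension of $\FF$. So we may assume that the points $P_1,\dots,P_D$ are rational and that $E$ is semistable. Let $C^0$ be the complement of the poles of $j$ in the base curve. Locally on $C^0$, write the fibers as $\CC/(\ZZ+\tau\ZZ)$, put $y=\operatorname{Im}\tau$, and let $z_i$ represent $P_i$.

The pullback $dA$ of the hyperbolic area form has total mass $\pi h_E/3$. We normalize $dd^c\log|t|^2=\delta_0$, so that $dd^c\log y=-dA/4\pi$. The Betti form $\omega_i=dd^c(2\pi(\operatorname{Im}z_i)^2/y)$ is non-negative and has total mass $\hh(P_i)$, by \cite{CDMZ}.

Let $N=AD$, where $A$ is a large even absolute constant. Define vectors $\theta(z),e(z)\in\CC^N$ by
\[
\theta_a(z)=\sum_{n\equiv a\ (N)}e^{\pi in^2\tau/N+2\pi inz},\qquad
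e(z)=(2Ny)^{1/4}e^{-\pi N(\operatorname{Im}z)^2/y}\theta(z).
\]
Under $\mathrm{SL}_2(\ZZ)\ltimes\ZZ^2$, the vector $e$ changes by a constant unitary matrix and a phase. Let $\Pi$ be the orthogonal projection onto the span of the $e(z_i)$. It has rank $D$, since $N>D$, and it extends across the points where the $z_i$ collide. We estimate its Hilbert--Schmidt energy $\mathcal D=\int_{C^0}\|d\Pi\|^2$ from both sides.

\smallskip
\emph{Upper bound.} The function $\Psi=\log|e(z_1)\wedge\dots\wedge e(z_D)|^2$ is well defined on $C^0$. The Fubini--Study form of the Grassmannian pulls back to $\|d\Pi\|^2/4\pi$. So
\[
dd^c\Psi=\frac{\|d\Pi\|^2}{4\pi}+\operatorname{div}\Bigl(\bigwedge_i\theta(z_i)\Bigr)-\frac{D}{8\pi}dA-N\sum_i\omega_i .
\]
At a point $w\in C^0$ the divisor has multiplicity at least $m_w=\sum_{i<l}i_w(P_i-P_l)$, because the wedge is alternating in the $z_i$.

At a pole $w$ of $j$ with local parameter $t$, choose the $z_i$ with $|\operatorname{Im}z_i|\le y$, and with $|z_i-z_l|\asymp|t|^{i_w(P_i-P_l)}$ whenever this exponent is positive. On the unit disc about $z_i$, the vector $\theta$ times the normalizing factor at $z_i$ is $O(y^{1/4})$. Taking divided differences, we find that $\Psi\le m_w\log|t|^2+O(\log\log|t|^{-1})$. So $dd^c\Psi$ has mass at least $m_w$ at these points too. Its total mass is zero, whence
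\[
\frac{\mathcal D}{4\pi}+\frac12\sum_{i\ne l}I(P_i-P_l)\le\frac{Dh_E}{24}+ND\hh(\mu).
\]
By \eqref{eq:identity}, $\mathcal D\le2\pi D^2\bigl(\|\mu\|^2+2A\hh(\mu)\bigr)$. It remains to prove that $\mathcal D\gg Dh_E$.

\smallskip
\emph{Fourier coefficients of $\Pi$.} Write $z=\beta_1+\beta_2\tau$. For a period $\xi=n\tau-m$, let $|\xi|_\tau=|\xi|/\sqrt y$. A Gaussian integral gives
\begin{equation}\label{eq:fourier}
e(z)e(z)^*=\sum_\xi e^{-\pi|\xi|_\tau^2/2N}e^{2\pi i(n\beta_1+m\beta_2)}U_\xi .
\end{equation}
Here $(U_\xi)_{ab}=e^{\pi im(2a-n)/N}$ if $a-b\equiv n\pmod N$, and is $0$ otherwise. Up to sign, $U_\xi$ depends only on $\xi$ modulo $N$. The matrices $U_\xi/\sqrt N$, for $\xi$ modulo $N$, form an orthonormal basis that does not depend on $\tau$. So the numbers $a_\xi=|\operatorname{tr}(\Pi U_\xi)|/\sqrt N$ satisfy
\begin{equation}\label{eq:axi}
\sum_{\xi\bmod N}a_\xi^2=D,\qquad a_0^2=\frac DA,\qquad\sum_{\xi\bmod N}|da_\xi|^2\le\|d\Pi\|^2.
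\end{equation}
They do not depend on the choice of periods, being determined by the Fourier coefficients of $|\Pi e|^2$.

Let $s=\min_{\xi\ne0}|\xi|_\tau$, and consider a fiber on which $s\ge\frac12$ and the $z_i$ are distinct. Take traces in \eqref{eq:fourier}. For large $A$ we get $|e|^2\ge N/2$, and the Fubini--Study form $\omega=dd^c\log|\theta|^2$ is at most $2N$ times the Haar probability measure.

Put $\rho=|\Pi e|^2/|e|^2$. Since $(1-\Pi)\theta$ is holomorphic and vanishes at each $z_i$, we have $dd^c\log(1-\rho)\ge\sum\delta_{z_i}-\omega$. Since $\rho$ is the squared cosine of the distance to a linear subspace, $d\rho\wedge d^c\rho\le\rho(1-\rho)\omega$. Integrating by parts,
\[
D-\int\rho^2\omega\le\int\rho^2\,dd^c\log(1-\rho)=\int\frac{2\rho\,d\rho\wedge d^c\rho}{1-\rho}\le2\int\rho^2\omega .
\]
So $|\Pi e|^4$ has mean at least $ND/24$. By \eqref{eq:fourier} and Parseval's identity,
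\[
\sum_\xi e^{-\pi|\xi|_\tau^2/N}a_\xi^2\ge D/24.
\]
By \eqref{eq:axi}, the term $\xi=0$ contributes $D/A$, and the terms with $|\xi|_\tau>R\sqrt N$ contribute $O(De^{-\pi R^2/2})$. So there is an absolute $R$ such that, for large $A$,
\begin{equation}\label{eq:mass}
\sum_{0<|\xi|_\tau\le R\sqrt N}a_\xi^2\ge\frac D{48}\qquad\text{whenever }s\ge\tfrac12.
\end{equation}
The locus $s\ge\frac12$ carries more than three quarters of the area of $C^0$.

\smallskip
\emph{Lower bound.} Let $Y\to C^0$ be the covering whose fibers are the sets of non-zero periods. On $Y$, the positive function $1/|\xi|_\tau$ is an eigenfunction of the hyperbolic Laplacian with eigenvalue $\frac14$. Integration by parts then gives
\[
\int_Y|dF|^2\ge\frac14\int_YF^2\,dA
\]
for every Lipschitz function $F$ with compact support. We take $F=\eta a_\xi$, where
\[
\eta=\max\Bigl\{0,\ 1-\delta\log^+\max\Bigl\{\frac{|\xi|_\tau}{R\sqrt N},\frac1{2s}\Bigr\}\Bigr\}.
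\]
The hyperbolic gradient of $\log|\xi|_\tau$ has length $\frac12$, so $|d\eta|^2\le\delta^2dA$. If $A>16R^2e^{4/\delta}$, the periods in one fiber on which $\eta\ne0$ are distinct modulo $N$. So \eqref{eq:axi} and \eqref{eq:mass} give
\[
\frac14\cdot\frac34\cdot\frac D{48}\cdot\frac{\pi h_E}3\le2\mathcal D+2\delta^2D\,\frac{\pi h_E}3 .
\]
Taking $\delta=1/32$ gives $\mathcal D\gg Dh_E$.
\end{proof}

\section{Reduction of the Discrepancy via Berkovich Curves}\label{app:red}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
Let $P_1,\dots,P_D$ be the points, and let $\Gamma$ be the group generated by them and $E[3]$. Let $\KK/\FF$ be a finite Galois extension over which $\Gamma$ is rational. Let $\zeta$ run over the extensions to $\KK$ of the Gauss valuation of $k(j)$, with residue fields $\KK_\zeta$. By the Grauert--Remmert stability theorem, the degrees $[\KK_\zeta:\FF_\alpha]$ above a given $\FF_\alpha$ add up to $[\KK:\FF]$.

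For $F\in\KK$, the degrees of its non-constant reductions in the $\KK_\zeta$ add up to at most $\deg F$. Taking $F=x(mP_i)$ and letting $m\to\infty$ gives $\hh(\bar\mu)\le\hh(\mu)$.

\smallskip
\emph{A smooth substitute for the discrepancy.} On $\RR^D$ put
\[
|v|^2=\frac1D\sum_iv_i^2,\qquad Q(v)=\frac1{2D^2}\sum_{i,l}\mathsf B_2(v_i-v_l).
\]
Then $Q\ge0$, and $Q-|\cdot|^2$ is concave. So $0\le Q(v+u)\le Q(v)+b\cdot u+|u|^2$ for some $b$ and all $u$. This forces $|b|^2\le4Q(v)$, and hence $Q(v+u)\le(Q(v)^{1/2}+|u|)^2$. Following Lasry and Lions \cite{LL}, set
\[
\Psi(v)=\sup_u\bigl(Q(v+u)-2|u|^2\bigr).
\]
This function is even and periodic, and $Q\le\Psi\le2Q$. The function $\Psi+2|\cdot|^2$ is a supremum of affine functions, so it is convex. The function $\Psi-2|\cdot|^2$ is the supremum over $u$ of the jointly concave function $Q(v+u)-|v+u|^2-|v-u|^2$, so it is concave. Thus $\Psi$ has a Lipschitz gradient, with Hessian bounded by $4|\cdot|^2$.

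Write $\f=(\f(P_1),\dots,\f(P_D))$. Let $w$ run over the poles of $j$ in $\KK$, and $\bar w$ over its poles in all the $\KK_\zeta$. It suffices to prove that
\begin{equation}\label{eq:flux}
\Bigl|\sum_w\operatorname{ord}_w(j^{-1})\Psi(\f_w)-\sum_{\bar w}\operatorname{ord}_{\bar w}(j^{-1})\Psi(\f_{\bar w})\Bigr|\le4\hh_\KK(\mu).
\end{equation}
Indeed, with $Q$ in place of $\Psi$, the two sums are $[\KK:\FF]\|\mu\|^2$ and $[\KK:\FF]\|\bar\mu\|^2$.

\smallskip
\emph{A graph joining the two sets of poles.} Let $\Omega$ be the locus $1<|j|<\infty$ in the Berkovich curve of $\KK$, and put $J=\log|j|$. We use the slope formula \cite[\S5]{BPR}. It says that for $F\in\KK^*$, the function $-\log|F|$ is piecewise affine and is locally constant off a finite graph. Its slope in a tangent direction is the order of the reduction of $F$ in that direction, so the outgoing slopes at a non-classical point add up to zero.

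Each point of $\Omega$ gives a homomorphism $\f:\Gamma\to\RR/\ZZ$, up to sign. The numbers $\dist(\f(P),\ZZ)$ for $P\in\Gamma$ determine $\pm\f$, so \eqref{eq:R} shows that it varies continuously. Since $\f$ is non-zero on $E[3]$, we can fix its sign locally. Near any point, each $P_i$ has a translate $P_i+T$ with $T\in E[3]$ and $\f(P_i+T)\notin\frac12\ZZ$. There \eqref{eq:R} expresses a real lift of $J\f(P_i)$ as $\pm\log|R(P_i+T)|$ plus a constant times $J$.

Hence there is a finite graph, containing a skeleton, off which $J$ and $\f$ are locally constant. Let $G$ be its part in $\Omega$. The functions $J$ and $J\f$ are affine on the edges of $G$, and their outgoing slopes add up to zero at each vertex. By \eqref{eq:R}, the ends of $G$ are of three kinds.
\begin{itemize}
\item A ray tends to each pole $w$. On it $J'=\operatorname{ord}_w(j^{-1})$, while $\f\to\pm\f_w$ and $J\f'\to0$.
\item An edge leaves a point $\zeta$ in each direction $\bar w$. On it $J'=\operatorname{ord}_{\bar w}(j^{-1})$, and $\f=\pm\f_{\bar w}$ is constant.
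\item On rays tending to other classical points, $J$ and $\f$ are eventually constant.
\end{itemize}
The derivative of $J\Psi(\f)$ is $J'\Psi+\nabla\Psi\cdot((J\f)'-\f J')$. This is linear in the slopes of $J$ and $J\f$, so its outgoing values also add up to zero at each vertex. The second derivative is at most $4J|\f'|^2$ in absolute value. Integrating over $G$ bounds the left side of \eqref{eq:flux} by $4\int_GJ|\f'|^2$.

It remains to show that $\int_GJ\f_i'^{\,2}\le\hh_\KK(P_i)$, where $\f_i=\f(P_i)$. Consider an interior point of an edge at which $m\f_i\in\ZZ$ and $\f_i'\ne0$. By \eqref{eq:R}, the two outgoing slopes of $\log|R(mP_i)|$ along the edge add up to $-2mJ|\f_i'|$. So $R(mP_i)$ has at least $2mJ|\f_i'|$ poles in the discs attached at that point. Such points occur with density $m|\f_i'|$. The total number of poles is $2m^2\hh_\KK(P_i)+O(1)$. Dividing by $2m^2$ and letting $m\to\infty$ completes the proof.
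\end{proof}

\end{document}
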